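\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}

\begin{document}

\title[Beyond Huber's exponent in variable curvature]{Effective equidistribution of closed geodesics beyond Huber's exponent in variable negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

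\begin{abstract}
We extend Huber's prime geodesic theorem, and the effective equidistribution of closed geodesics, to closed surfaces of variable negative curvature. For every $1/4$-pinched surface we obtain an expansion with finitely many secondary terms and an explicit error exponent. When the curvature is $4/9$-pinched and not constant, this exponent is strictly smaller than Huber's $3/4$. Selberg's trace formula is replaced by Hilbert--Schmidt estimates for transfer operators. The main technical input is a uniform bound for the number of pairs of geodesic segments with nearly equal lengths and nearby ends. The gain over $3/4$ comes from the singularity of the Bowen--Margulis measure.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a closed, connected, oriented surface with a smooth metric of negative curvature. We write $SX$ for its unit tangent bundle, $h$ for the topological entropy of the geodesic flow, and $\mu$ for the Bowen--Margulis probability measure. Closed geodesics $\gamma$ are oriented and may be iterates of a primitive one, denoted by $\gamma_0$. For continuous $f$ on $SX$, the theorems of Margulis and Bowen \cite{Margulis,Bowen72,PP} give
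\begin{equation}\label{eq:Margulis}
\Psi(T;f):=\sum_{l(\gamma)\le T}\int_{\gamma_0}f\,ds=\frac{e^{hT}}{h}\left(\int_{SX}f\,d\mu+o(1)\right).
\end{equation}
In constant curvature, the trace formula refines this to an expansion with error $e^{(3/4+\epsilon)hT}$. We show that such an expansion persists in variable curvature, and that the exponent then drops below $3/4$.

\begin{theorem}\label{thm:main}
Suppose that the curvature of $X$ takes values in $[-\frac94,-1]$ and is not constant.
\begin{enumerate}
\item There are $\theta_0<3/4$ and $s_1,\dots,s_n\in\mathbb C$ with $\Re(s_j)<h$ such that, for all $f\in C^2(SX)$ and $T\ge1$,
\[
\Psi(T;f)=\frac{e^{hT}}{h}\int_{SX}f\,d\mu+\sum_{j=1}^n\Pi_j(T;f)e^{s_jT}+O_X\bigl(\|f\|_{C^2}\,e^{\theta_0hT}\bigr).
\]
Here each $\Pi_j(T;\cdot)$ is a polynomial in $T$ whose coefficients are bounded linear functionals on $C^2(SX)$.
\item There is $c>0$ such that, uniformly for $e^{-hT/4}\le\Delta\le1$,
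\[
\sum_{T<l(\gamma)\le T+\Delta}\int_{\gamma_0}f\,ds=\frac{e^{h(T+\Delta)}-e^{hT}}{h}\left(\int_{SX}f\,d\mu+O_X\bigl(\|f\|_{C^2}\,e^{-cT}\bigr)\right).
\]
\end{enumerate}
\end{theorem}

The exponent is explicit. Let $\psi^u>0$ be the infinitesimal expansion rate of the unstable bundle, let $\Lambda$ be the largest Lyapunov exponent of an invariant probability measure, and let $\Pr$ denote topological pressure. Define $\delta$ and $D$ by
\[
\delta=\frac h\Lambda,\qquad \Pr\left(-\frac h2-\frac D2\,\psi^u\right)=0 .
\]
Then $\delta\le D\le1$, and $D=1$ only in constant curvature (Lemma~\ref{lem:D}). Put
\begin{equation}\label{eq:theta}
\theta=\begin{cases}
\dfrac1{2\delta}&\text{if }\frac12<\delta\le\frac23,\\[3mm]
1-\dfrac1{4-2(1-D)\eta},\quad\text{where }\eta=\dfrac{3\delta-2}{2\delta-1},&\text{if }\frac23\le\delta\le1.
\end{cases}
\end{equation}

\begin{theorem}\label{thm:explicit}
Suppose that $\Lambda<2h$, which holds whenever the curvature takes values in $[-4,-1]$. For every $\epsilon>0$, the expansion in Theorem~\ref{thm:main}(1) holds with $\theta_0=\theta+\epsilon$. The number of secondary terms and the implied constant may depend on $\epsilon$.
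\end{theorem}

For hyperbolic surfaces $\theta=3/4$, so the argument recovers the classical exponent and does not improve it. In variable curvature the gain is limited, since $\theta\ge\sqrt3-1$ always holds. We do not determine when the secondary terms are absent.

\subsection{Background}
For closed hyperbolic surfaces, Huber \cite{Huber} counted closed geodesics with error exponent $3/4$, the secondary terms coming from small eigenvalues. Zelditch \cite{Zelditch} obtained the corresponding formula with an eigenfunction as the weight $f$. Jung, Park and Zenz \cite{JPZ} made his estimate uniform in the eigenfunction. They deduced the exponent $3/4+\epsilon$ for smooth $f$ on $X$, with a norm involving about $20/\epsilon$ derivatives. Their theorem is the starting point of this article. For the modular group, $3/4$ was lowered by Iwaniec \cite{Iwaniec}, Luo and Sarnak \cite{LS}, Soundararajan and Young \cite{SY}, and most recently Acosta Reche \cite{AR}, who also treats congruence subgroups of quaternion algebras over $\mathbb Q$. These improvements rest on arithmetic.

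In variable curvature, Pollicott and Sharp \cite{PS} used Dolgopyat's method \cite{Dolgopyat} to prove the prime geodesic theorem with an error $O(e^{(h-c)T})$, for an unspecified $c>0$. Exponential error terms in higher dimensions and with weights are found in \cite{GLP,KO,Wu}. The work of Tsujii \cite{Tsujii08,Tsujii12} and of Faure and Tsujii \cite{FT} gives explicit information on resonances. In our normalization, it places the essential part of the spectrum in $\Re(s)\le\Lambda/2$.

The closest earlier counting result is due to Tsujii \cite{Tsujii15}. He asked whether a formula as precise as Huber's is available for more general hyperbolic flows, by a more flexible method. For generic expanding semiflows he proved one with exponent $1-1/(4\lceil\Lambda/h\rceil)+\epsilon$, which is $7/8+\epsilon$ when $h<\Lambda\le2h$. Theorems~\ref{thm:main} and~\ref{thm:explicit} answer his question for all pinched surfaces in the stated ranges, with no genericity assumption.

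\subsection{Replacing the trace formula and structure of the proof}
Put $N=e^{hT}$. Smoothing the cutoff $l(\gamma)\le T$ at scale $1/\lambda$ costs $N/\lambda$, and leaves the frequencies up to $\lambda$ to be estimated. There are two difficulties.
\begin{enumerate}
\item[(i)] Summing $\lambda^2$ resonances with real part at most $\Lambda/2$ in absolute value leads to the exponent $\frac12+\frac1{4\delta}$. This exceeds $3/4$ as soon as the curvature varies.
\item[(ii)] Even a perfect analogue of the constant curvature estimate, namely $N^{1/2}\lambda$, only gives $3/4$.
\end{enumerate}

For (i), we cut a closed geodesic into two segments. By the contact structure, its length is the sum of their lengths and of two junction terms, and each junction term is the phase of a Fourier integral operator. The sum over closed geodesics becomes a trace, which we bound by two Hilbert--Schmidt norms. This is done in Section~\ref{sec:trace}. The $L^2$ estimate used there is a version of Tsujii's argument \cite{Tsujii08}, and the passage to periodic orbits adapts Ruelle's lemma \cite{Ruelle}. On average over the frequency, a Hilbert--Schmidt norm counts pairs of segments with nearby ends and nearly equal lengths. Section~\ref{sec:collisions} bounds the number of these collisions by the transversality method of Kaufman \cite{Kaufman}.

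For (ii), we fix the itinerary of the geodesic around both junctions, up to transverse scale $\rho$. This multiplies the effective frequency, and hence the operator norms, by $\rho$. Summing over the fixed itineraries costs $\rho^{-D}$. The two effects cancel in constant curvature, and otherwise leave a saving $\rho^{1-D}$. This is carried out in Section~\ref{sec:equi}. The fractal structure at the junctions is exploited in the spirit of Dyatlov and Zahl \cite{DZ}, and the rescaling is akin to the one used for incidences by Cohen, Pohoata and Zakharov \cite{CPZ}.

\begin{remark}
The proof of the expansion in Theorem~\ref{thm:explicit} uses only that the flow is a smooth contact Anosov flow on a closed connected $3$-manifold with $\Lambda<2h$.
\end{remark}

\subsection*{Notations}
\begin{itemize}
\item $A\ll B$ means $|A|\le CB$, and $A\asymp B$ means $A\ll B\ll A$. Constants may depend on $X$, on $\epsilon$, and on other parameters declared fixed. The value of $\epsilon$ may change from line to line.
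\item We write $s=\sigma+i\tau$. The relation $|\tau|\asymp\lambda$ always means $\lambda/4\le|\tau|\le4\lambda$.
\item We normalize $\|f\|_{C^2}\le1$, and put $N=e^{hT}$.
\end{itemize}

\section{Preliminary}

\subsection{Markov sections}
Let $g^t$ be the geodesic flow and $\Theta$ its invariant contact form. The form $\Theta$ equals $1$ on the generator of the flow and vanishes on the strong stable and unstable bundles. By Hurder and Katok \cite{HK}, the weak bundles are $C^{1+\alpha}$ for every $\alpha<1$. Intersecting with $\ker\Theta$ shows the same for the strong bundles.

We use a Markov section \cite{Ratner,Bowen73} in the following standard form; compare \cite{Dolgopyat,PS}. There is a finite strongly connected directed graph. Each vertex $i$ carries a point $o_i\in SX$ and compact arcs $U_i$ and $S_i$ through $o_i$, lying in its strong unstable and strong stable leaf. We identify these arcs with intervals so that $o_i$ becomes $0$. For $x\in U_i$ and $z\in S_i$, let $[x,z]$ be the point of the local strong stable leaf of $x$ which lies on the local weak unstable leaf of $z$. The rectangles $[U_i,S_i]$ form a cross-section. Each edge $e$ from $i$ to $j$ carries embeddings $v_e:U_j\to U_i$ and $\check v_e:S_i\to S_j$, and a return time $r_e:U_j\to(0,\infty)$, with
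\begin{equation}\label{eq:Markov}
g^{r_e(y)}[v_ey,z]=[y,\check v_ez].
\end{equation}
The arcs $v_e(U_j)$ for the edges leaving $i$ tile $U_i$, and the arcs $\check v_e(S_i)$ for the edges entering $j$ tile $S_j$. The maps $[\cdot,\cdot]$, $v_e$, $\check v_e$ and $r_e$ are $C^{1+\alpha}$ for every $\alpha<1$. Put $U=\bigsqcup U_i$ and $S=\bigsqcup S_i$.

On each rectangle write $d\Theta=L(x,z)\,dz\wedge dx$. Then $L$ is $C^\alpha$ and nowhere zero. Set
\begin{equation}\label{eq:Phi}
\Phi(x,z)=\int_0^x\!\!\int_0^zL(x',z')\,dz'\,dx' .
\end{equation}

\subsection{Words and lengths}
A \emph{word} is a finite path in the graph, and there is an empty word at each vertex. For a word $a=e_1\cdots e_k$ from $i$ to $j$, let $v_a=v_{e_1}\circ\dots\circ v_{e_k}$ and $\check v_a=\check v_{e_k}\circ\dots\circ\check v_{e_1}$. Define $r_a$ by the rule $r_{ab}=r_a\circ v_b+r_b$, so that \eqref{eq:Markov} holds for words. Put
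\[
U_a=v_a(U_j),\qquad S_a=\check v_a(S_i),\qquad x_a=v_a(0),\qquad z_a=\check v_a(0),\qquad \ell_a=r_a(0).
\]
Thus $\ell_a\asymp k$. Let $\rho_a$ be the $|d\Theta|$-area of $[U_a,S_i]$, which equals that of $[U_j,S_a]$. We scale the area so that $\rho_a\le1$. By hyperbolicity, $\rho_a$ decays exponentially in $k$.

A non-empty word $w$ is \emph{closed} if it ends where it starts. It then codes a closed geodesic of length $l(w)=r_w(y)$, where $y\in U_w$ is the fixed point of $v_w$. The boundaries of the rectangles lie in finitely many weak leaves, and each weak leaf contains at most one closed orbit. So the correspondence between primitive closed geodesics and primitive closed words up to rotation is bijective, with finitely many exceptions on either side.

\begin{lemma}\label{lem:words}
For all words $a$ and $ab$,
\begin{gather}
r_a(y)=\ell_a+\Phi(y,z_a),\qquad \ell_{ab}=\ell_a+\ell_b+\Phi(x_b,z_a),\label{eq:length}\\
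|v_a'|\asymp|\check v_a'|\asymp\rho_a,\qquad \rho_{ab}\asymp\rho_a\rho_b,\qquad \rho_{ab}\le\min\{\rho_a,\rho_b\},\qquad e^{-\Lambda\ell_a}\ll\rho_a.\label{eq:rho}
\end{gather}
\end{lemma}
\begin{proof}
On a rectangle, $\Theta$ vanishes along the arcs $x=\mathrm{const}$ and along $z=0$. Hence $\Theta=\partial_x\Phi\,dx$ there. Evaluating $\Theta$ on the velocity of the curve $y\mapsto g^{r_a(y)}(v_ay)=[y,z_a]$ gives $r_a'(y)=\partial_x\Phi(y,z_a)$. This proves \eqref{eq:length}.

Invariance of $d\Theta$ gives $L(y,\check v_az)\,\check v_a'(z)=L(v_ay,z)\,v_a'(y)$ for all $y$ and $z$, which implies the first two estimates in \eqref{eq:rho}. The third holds since $U_{ab}\subset U_a$ and $S_{ab}\subset S_b$. For a closed word, $|v_w'|\ge e^{-\Lambda l(w)}$ at the fixed point. Every word can be closed up with $O(1)$ further edges, and the last estimate follows.
\end{proof}

\subsection{Counting words}
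For $0<\rho\le1$, let $\cS(\rho)$ be the set of words with $\rho_a\le\rho$ having no proper prefix with this property. Define $\cS^*(\rho)$ in the same way with suffixes. All these words satisfy $\rho_a\asymp\rho$. Let $\cW(u)$ be the set of words with $|\ell_a-u|\le C$, where $C$ is any fixed constant.

\begin{lemma}\label{lem:count}
The arcs $U_a$ have bounded overlap when $a$ runs over $\cW(u)$, or over the words with $\rho_a\asymp\rho$. For every interval $I$ of length $d$,
\begin{equation}\label{eq:Frostman}
\#\{a\in\cW(u):U_a\cap I\ne\emptyset\}\ll1+e^{hu}d^{\,\delta}.
\end{equation}
The same statements hold for the arcs $S_a$. Moreover,
\begin{equation}\label{eq:sums}
\#\cW(u)\ll e^{hu},\qquad\sum_{a\in\cW(u)}\rho_a\ll1,\qquad\sum_{a\in\cW(u)}\rho_a^{2/3}\ll e^{hu/3}.
\end{equation}
\end{lemma}
\begin{proof}
Two arcs $U_a$, $U_{a'}$ have disjoint interiors unless one word is a prefix of the other. In either family, the words then differ by $O(1)$ edges. This proves bounded overlap.

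The Gibbs measure of the potential $-hr$, whose pressure is zero \cite{PP}, projects to a measure $m$ on $U$ with $m(U_a)\asymp e^{-h\ell_a}\ll\rho_a^\delta$. For $d\le1$, the interval $I$ is covered by $O(1)$ arcs $U_p$ with $p\in\cS(d)$. Hence $m(I)\ll d^{\,\delta}$. All but $O(1)$ of the arcs counted in \eqref{eq:Frostman} lie inside $I$, and each has measure $\asymp e^{-hu}$. This gives \eqref{eq:Frostman}. The arcs $S_a$ are treated by time reversal. The first two bounds in \eqref{eq:sums} follow from bounded overlap, and the third from H\"older's inequality.
\end{proof}

\subsection{The exponent $D$}
\begin{lemma}\label{lem:D}
We have $\delta\le D\le1$, and $D<1$ unless the curvature is constant. For fixed $C$ and $0<\rho\le1$,
\begin{equation}\label{eq:Renyi}
\sum_{a:\ \rho_a\ge\rho/C}e^{-h\ell_a/2}\ll\rho^{-D/2-\epsilon}.
\end{equation}
\end{lemma}
\begin{proof}
The function $q\mapsto\Pr(-h/2-q\psi^u)$ is strictly decreasing. Testing the variational principle on $\mu$ shows that it is non-negative at $q=\delta/2$. Since $\Pr(-h)=\Pr(-\psi^u)=0$, convexity shows that it is non-positive at $q=1/2$. If it vanishes there, then an equilibrium state of $-h/2-\psi^u/2$ is an equilibrium state of both $-h$ and $-\psi^u$. In that case $\mu$ is the Liouville measure, and the curvature is constant by Katok's theorem \cite{Katok}.

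For $q>D/2$ the pressure is negative, so $\sum_ae^{-h\ell_a/2}\rho_a^q$ converges. This implies \eqref{eq:Renyi}.
\end{proof}

\subsection{Period integrals}
The following is Sinai's reduction \cite{Sinai} to functions of the future.

\begin{lemma}\label{lem:Sinai}
There is a function $\varphi$ on infinite forward paths, linear in $f$, such that
\begin{equation}\label{eq:Holder}
|\varphi|\ll1,\qquad|\varphi(\omega)-\varphi(\omega')|\ll\rho_a^{2/3}\quad\text{whenever $\omega$ and $\omega'$ both begin with $a$},
\end{equation}
and, with $w$ running over closed words and $w^\infty=www\cdots$,
\begin{equation}\label{eq:coding}
\Psi(T;f)=\sum_{l(w)\le T}\varphi(w^\infty)+O(T).
\end{equation}
\end{lemma}
\begin{proof}
The function $F_e(y,z)=\int_0^{r_e(y)}f(g^t[v_ey,z])\,dt$ is bounded in $C^{1+2/3}$. For $\omega=e_1e_2\cdots$, let $y_k\in U$ be the point coded by $e_{k+1}e_{k+2}\cdots$, and put
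\[
\varphi(\omega)=F_{e_1}(y_1,0)+\sum_{k\ge2}\bigl(F_{e_k}(y_k,z_{e_1\cdots e_{k-1}})-F_{e_k}(y_k,z_{e_2\cdots e_{k-1}})\bigr).
\]
The $k$-th term is $O(\rho_k)$, where $\rho_k=\rho_{e_1\cdots e_k}$. Suppose that $\omega$ and $\omega'$ begin with $a=e_1\cdots e_n$. For $k\le n$ we have $|y_k-y_k'|\ll\rho_a/\rho_k$, so their $k$-th terms differ by $O(\rho_k^{2/3}\rho_a/\rho_k)$. The terms with $k>n$ total $O(\rho_a)$. Summing gives \eqref{eq:Holder}.

When $\varphi$ is summed over the rotations of a primitive closed word, the series telescopes to $\int_{\gamma_0}f\,ds$. The exceptional orbits and their iterates contribute $O(T)$.
\end{proof}

For a finite word $a$, let $\varphi(a)$ be the value of $\varphi$ on some fixed infinite extension of $a$. From now on, only \eqref{eq:Holder} is used.

\subsection{Sobolev spaces}
For $\lambda\ge1$, let $H_\lambda(U)$ be the Sobolev space $H^1(U)$ with the norm
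\[
\|\phi\|_\lambda^2=\lambda\int|\phi|^2+\lambda^{-1}\int|\phi'|^2 .
\]
Define $H_\lambda(S)$ likewise, and denote dual spaces by $H^*_\lambda$. The reproducing kernel $G_\lambda$ is the Neumann Green function of $\lambda-\lambda^{-1}\partial^2$. It vanishes between different components and satisfies $0\le G_\lambda(x,x')\ll e^{-\lambda|x-x'|}$.

We identify a function $K\in H_\lambda(U)\otimes H_\lambda(S)$ with the Hilbert--Schmidt operator $H_\lambda^*(S)\to H_\lambda(U)$ which sends the point mass $\delta_z$ to $K(\cdot,z)$. Its Hilbert--Schmidt norm $\|K\|_\lambda$ satisfies
\begin{equation}\label{eq:Sobolev}
\sup|K|\ll\|K\|_\lambda,\qquad\int_U\sup_z|\partial_xK(x,z)|\,dx\ll\lambda^{1/2}\|K\|_\lambda .
\end{equation}
Dually, we identify a measure $\nu=\sum_k\beta_k\delta_{(x_k,z_k)}$ on $U\times S$ with the operator $\phi\mapsto\sum_k\beta_k\phi(x_k)\delta_{z_k}$ from $H_\lambda(U)$ to $H^*_\lambda(S)$. Its Hilbert--Schmidt norm is given by
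\begin{equation}\label{eq:HS}
\|\nu\|_\lambda^2=\sum_{k,l}\beta_k\overline{\beta_l}\,G_\lambda(x_k,x_l)\,G_\lambda(z_k,z_l),
\end{equation}
and $|\int K\,d\nu|\le\|\nu\|_\lambda\|K\|_\lambda$.

\section{A trace formula for the weighted zeta function}\label{sec:trace}

In this section we express
\[
Z(s)=\sum_{w\text{ closed}}\varphi(w^\infty)e^{-sl(w)},\qquad\sigma>h,
\]
in terms of transfer operators. Throughout, $0\le\sigma\le h+1$.

\subsection{The junction operator}
Call a function of the form \eqref{eq:Phi} on some $U_j\times S_i$ an \emph{admissible phase} if its density is continuous, is $\asymp1$ in absolute value, and is $\alpha$-H\"older in $x$ uniformly in $z$, for every $\alpha<1$. Our estimates depend only on the constants in these conditions.

\begin{lemma}\label{lem:sieve}
Let $\Phi$ be admissible, $|\tau|\asymp\lambda\ge1$, and $1/\lambda\le\rho\le1$. Suppose that every interval of length $\rho$ contains $O(1)$ members of a family $(z_k)$. Then
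\[
\Bigl\|\sum_ke^{-s\Phi(\cdot,z_k)}\phi_k\Bigr\|_\lambda^2\ll\lambda^\epsilon\rho^{-1}\sum_k\|\phi_k\|_{\rho\lambda}^2 .
\]
\end{lemma}
\begin{proof}
Put $\Omega=\rho\lambda$ and $n_k=\|\phi_k\|_\Omega$. The product $W=\phi_k\overline{\phi_l}$ satisfies
\[
\|W\|_{L^1}\le\Omega^{-1}n_kn_l,\qquad\|W\|_{L^\infty}+\|W'\|_{L^1}\ll n_kn_l .
\]
We claim that, for $b$ bounded in $C^\alpha$,
\begin{equation}\label{eq:offdiag}
\Bigl|\int e^{-i\tau(\Phi(x,z_k)-\Phi(x,z_l))}b\,W\,dx\Bigr|\ll\Omega^{-1}n_kn_l\left(1+\frac{|z_k-z_l|}\rho\right)^{-\alpha}.
\end{equation}
We may assume that $\Xi=\lambda|z_k-z_l|\ge\Omega$. The phase is then $\Xi\psi$, where $|\psi'|\asymp1$ and $\psi'$ is bounded in $C^\alpha$. Mollifying $b/\psi'$ at scale $1/\Xi$ gives a function $b_1$ with $|b-\psi'b_1|\ll\Xi^{-\alpha}$ and $|b_1'|\ll\Xi^{1-\alpha}$. Replace $b$ by $\psi'b_1$ and integrate by parts. The integral is $O\bigl(n_kn_l(\Xi^{-\alpha}\Omega^{-1}+\Xi^{-1})\bigr)$, which proves \eqref{eq:offdiag}.

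By Schur's test, for any functions $b_k$ bounded in $C^\alpha$,
\[
\lambda\int\Bigl|\sum_kb_ke^{-i\tau\Phi(x,z_k)}\phi_k\Bigr|^2dx\ll\lambda^{1-\alpha}\rho^{-1}\sum_kn_k^2 .
\]
Taking $b_k=e^{-\sigma\Phi}$ bounds the $L^2$ part of the norm. Taking $b_k=(s/\lambda)e^{-\sigma\Phi}\partial_x\Phi$ bounds the terms in which the derivative falls on the exponential. There are $O(1/\rho)$ indices, so by Cauchy--Schwarz the remaining terms contribute $\ll\lambda^{-1}\rho^{-1}\sum_k\int|\phi_k'|^2\le\sum_kn_k^2$.
\end{proof}

\begin{lemma}\label{lem:B}
Let $\Phi$ be admissible and $|\tau|\asymp\lambda\ge1$. The operator $\cB_s:H^*_\lambda\to H_\lambda$ with kernel $e^{-s\Phi(x,z)}$ has operator norm $O(\lambda^{1/2+\epsilon})$ and Hilbert--Schmidt norm $O(\lambda)$.
\end{lemma}
\begin{proof}
The Hilbert--Schmidt bound follows by differentiating the kernel once in each variable.

For the operator norm, let $(\chi_k)$ be a partition of unity in $z$ at scale $1/\lambda$, centered at points $z_k$. For $\nu\in H_\lambda^*$ we have $\cB_s\nu=\sum_ke^{-s\Phi(\cdot,z_k)}\phi_k$, where
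\[
\phi_k(x)=\nu(\xi_{k,x}),\qquad\xi_{k,x}(z)=\chi_k(z)\,e^{-s(\Phi(x,z)-\Phi(x,z_k))}.
\]
Both $\xi_{k,x}$ and $\partial_x\xi_{k,x}$ are $O(1)$ and have $z$-derivative $O(\lambda)$. So they are bounded in $H_\lambda$, and their supports have bounded overlap as $k$ varies. By duality, $\sum_k(|\phi_k(x)|^2+|\phi_k'(x)|^2)\ll\|\nu\|_{H^*_\lambda}^2$ for each $x$. Now apply Lemma~\ref{lem:sieve} with $\rho=1/\lambda$.
\end{proof}

In the rest of this section, $\cB_s:H_\lambda^*(S)\to H_\lambda(U)$ is the direct sum of these operators over the rectangles.

\subsection{The resolvent}
For a word $a$ ending at $j$, let $\cL_a\phi=e^{-sr_a}\,\phi\circ v_a$ on $U_j$, extended by zero. Then $\cL_{ab}=\cL_b\cL_a$. For a family $\cF$ of words, put $\cL_\cF=\sum_{a\in\cF}\cL_a$.

Suppose that the arcs $U_a$, $a\in\cF$, have bounded overlap, and that $|s|\ll\lambda$. Replacing $\phi\circ v_a$ by $\phi(x_a)$ and using \eqref{eq:length}, we get
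\begin{equation}\label{eq:finiterank}
\cL_\cF=\cB_s\sum_{a\in\cF}e^{-s\ell_a}\delta_{(x_a,z_a)}+\cE_\cF,\qquad\|\cE_\cF\|_{H_\lambda\to H_\lambda}\ll\lambda\max_{a\in\cF}e^{-\sigma\ell_a}.
\end{equation}
Indeed, $\|\phi\circ v_a-\phi(x_a)\|_{H^1}\ll\rho_a^{1/2}\|\phi'\|_{L^2(U_a)}$. The sum of these quantities is $\ll\|\phi'\|_{L^2}\le\lambda^{1/2}\|\phi\|_\lambda$, and multiplication by $e^{-s\Phi(\cdot,z_a)}$ maps $H^1$ to $H_\lambda$ with norm $O(\lambda^{1/2})$.

\begin{proposition}\label{prop:resolvent}
The sum $\cR_s=\sum_a\cL_a$ over all words converges on $H^1(U)$ for $\sigma>h$, and continues meromorphically to $\sigma>0$. Fix $\sigma_0>\Lambda/2$. There is $\lambda_*$ such that, for $\sigma\ge\sigma_0$ and $|\tau|\asymp\lambda\ge\lambda_*$, the continuation is holomorphic and $\|\cR_s\|_{H_\lambda\to H_\lambda}\ll\lambda^\epsilon$.
\end{proposition}
\begin{proof}
Convergence follows from \eqref{eq:sums}. For small $\rho$, every word is uniquely a product of words in $\cS(\rho)$ followed by a word $b$ with $\rho_b>\rho$. Hence
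\begin{equation}\label{eq:Neumann}
\cR_s=\cL_{\{b:\ \rho_b>\rho\}}\,\bigl(1-\cL_{\cS(\rho)}\bigr)^{-1}.
\end{equation}
On a compact subset of $\sigma>0$, and for $\rho$ small enough, \eqref{eq:finiterank} writes $\cL_{\cS(\rho)}$ as an operator of finite rank plus one of norm at most $1/2$. The analytic Fredholm theorem gives the continuation.

Now let $|\tau|\asymp\lambda$, and let $\cF$ consist of words with $\rho_a\asymp\rho$, where $\rho\ge1/\lambda$. The norm $\|\phi\circ v_a\|_{\rho\lambda}$ is comparable to the $H_\lambda$-norm of $\phi$ on $U_a$, and $e^{-\sigma\ell_a}\ll\rho^{\sigma/\Lambda}$. Lemmas~\ref{lem:count} and~\ref{lem:sieve} therefore give
\[
\|\cL_\cF\|_{H_\lambda\to H_\lambda}\ll\lambda^\epsilon\rho^{\sigma/\Lambda-1/2}.
\]
Use \eqref{eq:Neumann} with $\rho=1/\lambda$. For large $\lambda$ we get $\|\cL_{\cS(1/\lambda)}\|\le1/2$, and a dyadic decomposition bounds the first factor by $O(\lambda^\epsilon)$.
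\end{proof}

\subsection{The trace formula}
For $u\ge1$, let $\cA$ be the set of words with $\ell_A\ge u$ having no proper prefix with this property. Define $\cA^*$ likewise with suffixes. Both sets are contained in $\cW(u)$.

Let $Z_u(s)$ be the part of $Z(s)$ coming from closed words of the form $AMB$, with $A\in\cA$, $B\in\cA^*$ and $M$ arbitrary. The finitely many omitted words satisfy $l(w)\le2u+O(1)$. Put
\[
\nu_s=\sum_{A\in\cA}\varphi(A)e^{-s\ell_A}\delta_{(x_A,z_A)},\qquad\nu_s^*=\sum_{B\in\cA^*}e^{-s\ell_B}\delta_{(x_B,z_B)}.
\]

\begin{proposition}\label{prop:trace}
The function $Z$ is meromorphic in $\sigma>\Lambda/2$. Its poles are poles of $\cR_s$ of at least the same order, and away from those it is locally bounded, uniformly in $\varphi$. For $\sigma\ge\sigma_0$, $|\tau|\asymp\lambda\ge\lambda_*$ and $e^{hu}\le\lambda^3$,
\begin{equation}\label{eq:Zbound}
|Z_u(s)|\ll\lambda^{1+\epsilon}\Bigl(\|\nu_s\|_\lambda^2+\|\nu^*_s\|_\lambda^2+e^{-2\sigma u}(\lambda^2+e^{hu})\Bigr).
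\end{equation}
In particular, $Z$ grows at most polynomially in $\sigma_0\le\sigma\le h+1$ as $|\tau|\to\infty$.
\end{proposition}
\begin{proof}
Let $K_s$ be the kernel of $\cL_{\cA^*}\cR_s\cB_s$. Let $A$ be any word, and let $x$ lie in the arc $U_i$ of its initial vertex. By \eqref{eq:length}, for $\sigma>h$,
\[
\sum_{M,\ B\in\cA^*:\ AMB\text{ closed}}e^{-sr_{AMB}(x)}=e^{-s\ell_A}K_s(x,z_A).
\]
Let $\cA^+$ be the set of words having a prefix in $\cA$, and let $A^-$ denote $A$ with its last edge removed. For a closed word $w=w'B$ with $w'\in\cA^+$ and $B\in\cA^*$, telescope the quantity $\varphi(A)e^{-sr_w(x_A)}$ along the prefixes $A\in\cA^+$ of $w'$. Summing over $w$, we obtain
\begin{equation}\label{eq:trace}
\begin{aligned}
Z_u(s)=\int K_s\,d\nu_s
&+\sum_{A\in\cA^+\setminus\cA}e^{-s\ell_A}\bigl(\varphi(A)K_s(x_A,z_A)-\varphi(A^-)K_s(x_{A^-},z_A)\bigr)\\
&+\sum_{\substack{w=w'B\text{ closed}\\ w'\in\cA^+,\ B\in\cA^*}}\bigl(\varphi(w^\infty)e^{-sl(w)}-\varphi(w')e^{-sr_w(x_{w'})}\bigr).
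\end{aligned}
\end{equation}

In the first sum, $x_A$ and $x_{A^-}$ both lie in $U_{A^-}$. By \eqref{eq:Holder}, \eqref{eq:Sobolev} and Lemma~\ref{lem:count}, the terms with $\ell_A=u+n+O(1)$ contribute
\[
\ll e^{-\sigma(u+n)}\bigl(\lambda^{1/2}+e^{h(u+n)/3}\bigr)\|K_s\|_\lambda .
\]
In the second sum, each term is $\ll e^{-\sigma(\ell_{w'}+\ell_B)}\bigl(|s|\rho_{w'}+\rho_{w'}^{2/3}\bigr)$. Since $\Lambda/2>h/3$, both series converge locally uniformly in $\sigma>\Lambda/2$, away from the poles of $\cR_s$. This proves the first two assertions.

For $|\tau|\asymp\lambda$ and $e^{hu/3}\le\lambda$, the same estimates and \eqref{eq:sums} give
\[
|Z_u(s)|\ll\bigl(\|\nu_s\|_\lambda+\lambda e^{-\sigma u}\bigr)\|K_s\|_\lambda+\lambda e^{(h-2\sigma)u}.
\]
By \eqref{eq:finiterank}, $K_s=\cB_s\nu_s^*\cR_s\cB_s+\cE_{\cA^*}\cR_s\cB_s$. In the first term we use the Hilbert--Schmidt norm of $\nu_s^*$, and in the second that of $\cB_s$. Lemma~\ref{lem:B} and Proposition~\ref{prop:resolvent} yield
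\[
\|K_s\|_\lambda\ll\lambda^{1+\epsilon}\bigl(\|\nu_s^*\|_\lambda+\lambda e^{-\sigma u}\bigr).
\]
This proves \eqref{eq:Zbound}. Polynomial growth is the case $u=1$.
\end{proof}

\section{Uniform estimates on collisions}\label{sec:collisions}

Let $T\ge1$, $\lambda\ge1$ and $1/\lambda\le\rho\le1$, and fix a constant $C$. Let $\cC$ be the set of words with $\rho/C\le\rho_a\le\rho$. For $a,c\in\cC$, let $\cP(a,c)$ be the set of words $P$ for which $aPc$ is defined and
\[
|\ell_a+2\ell_P+\ell_c-T|\le C .
\]
By \eqref{eq:sums} and \eqref{eq:Renyi},
\begin{equation}\label{eq:diag}
\sum_{a,c\in\cC}\#\cP(a,c)\ll N^{1/2}\Bigl(\sum_{a\in\cC}e^{-h\ell_a/2}\Bigr)^2\ll N^{1/2}\rho^{-D-\epsilon}.
\end{equation}

\begin{proposition}\label{prop:collisions}
For any coefficients $\beta_{a,P,c}\ll1$, the measures
\[
\nu_{a,c}(\tau)=\sum_{P\in\cP(a,c)}\beta_{a,P,c}\,e^{-i\tau\ell_{aPc}}\,\delta_{(x_P,z_P)}
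\]
satisfy
\[
\sum_{a,c\in\cC}\frac1\lambda\int_{|\tau|\le4\lambda}\|\nu_{a,c}(\tau)\|_{\rho\lambda}^2\,d\tau\ll(N\lambda)^\epsilon\Bigl(N^{1/2}\rho^{-D}+N\lambda^{-3\delta}\rho^{-2\delta}\Bigr).
\]
\end{proposition}
\begin{proof}
Put $\lambda'=\rho\lambda$.
\medskip

\noindent\emph{Step 1: Reduction to a counting problem.}
Majorize the indicator function of $[-4\lambda,4\lambda]$ by a Fej\'er kernel whose Fourier transform is supported in $[-1/\lambda,1/\lambda]$. By \eqref{eq:HS}, the term indexed by $(a,c)$ is
\[
\ll\sum_{\substack{P,P'\in\cP(a,c)\\|\ell_{aPc}-\ell_{aP'c}|\le1/\lambda}}e^{-\lambda'|x_P-x_{P'}|-\lambda'|z_P-z_{P'}|}.
\]
Divide the space of triples $(x_P,z_P,\ell_{aPc})$ into boxes with sides $1/\lambda'$, $1/\lambda'$ and $1/\lambda$. By Schur's test, the last sum is bounded by a constant times the number of pairs $(P,P')$ lying in a common box.

Call $P$ \emph{long} if $P=pbq$ with $p\in\cS(1/\lambda')$ and $q\in\cS^*(1/\lambda')$. The first two sides of a box meet $O(1)$ of the arcs $U_p$ and $S_q$. If a word in the box is not long, then it is a prefix of one of these $p$, or it is the union of one $p$ and one $q$ which overlap. So each box contains $O(\log2\lambda)$ words which are not long, and the pairs of such words are covered by \eqref{eq:diag}.

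By Cauchy--Schwarz, it remains to consider pairs of long words with the same $p$ and $q$. That is, we must count the tuples $(a,c,p,q,b,b')$ with $pbq,\,pb'q\in\cP(a,c)$ and
\begin{equation}\label{eq:collision}
|\ell_{apbqc}-\ell_{apb'qc}|\le1/\lambda .
\end{equation}
At the cost of a factor $N^\epsilon$, we confine each of $\ell_a,\ell_c,\ell_p,\ell_q$ to a unit interval. Then $b,b'\in\cW(t)$, where $t=(T-\ell_a-\ell_c)/2-\ell_p-\ell_q$. By \eqref{eq:rho},
\begin{equation}\label{eq:bookkeeping}
e^{h(\ell_a+\ell_p+\ell_q+\ell_c)}e^{2ht}\lambda^{-\delta}\asymp Ne^{-h(\ell_p+\ell_q)}\lambda^{-\delta}\ll N\lambda^{-3\delta}\rho^{-2\delta}.
\end{equation}

\noindent\emph{Step 2: Close pairs.}
Put $x=x_{qc}$, $d=|v_bx-v_{b'}x|$ and $d_*=\max\{1/\lambda,e^{-ht/\delta}\}$. Given $(a,c,p,q,b)$, there are $O(1+e^{ht}\lambda^{-\delta})$ words $b'$ with $d\le d_*$, by \eqref{eq:Frostman}. The term $1$ contributes at most \eqref{eq:diag}. By \eqref{eq:sums}, the other term contributes at most \eqref{eq:bookkeeping}.
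\medskip

\noindent\emph{Step 3: Transversal pairs.}
Now let $d$ lie in a dyadic range $[d_0,2d_0]$ with $d_0\ge d_*$. By \eqref{eq:Frostman} and \eqref{eq:sums}, the number of tuples $(q,c,b,b')$ is
\[
\ll e^{h(\ell_q+\ell_c)}e^{2ht}d_0^{\,\delta}.
\]
Fix one of them. By \eqref{eq:length}, the difference in \eqref{eq:collision} is the value at $z=z_{ap}$ of the function
\[
z\longmapsto\ell_{bqc}-\ell_{b'qc}+\Phi(v_bx,z)-\Phi(v_{b'}x,z).
\]
Its derivative is $\int_{v_{b'}x}^{v_bx}L(x',z)\,dx'$, which has constant sign and size $\asymp d_0$. So $z_{ap}$ lies in a fixed interval of length $O(1/(\lambda d_0))$. The word $ap$ determines the pair $(a,p)$ up to $O(1)$ choices. By \eqref{eq:Frostman}, the number of pairs $(a,p)$ is therefore
\[
\ll1+e^{h(\ell_a+\ell_p)}(\lambda d_0)^{-\delta}\ll e^{h(\ell_a+\ell_p)}(\lambda d_0)^{-\delta}.
\]
In the last step we used $d_0\ll1$ and $e^{-h\ell_{ap}}\ll\rho_{ap}^\delta\asymp\lambda^{-\delta}$. The product of the two counts is bounded by \eqref{eq:bookkeeping}, and there are $O(\log2\lambda)$ dyadic ranges.
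\end{proof}

\section{Effective equidistribution of closed geodesics}\label{sec:equi}

We use two mean value estimates. The first suffices for $\theta\ge3/4$. The second treats the highest frequencies and produces the gain over $3/4$.

\subsection{Mean values}
\begin{proposition}\label{prop:low}
Fix $\sigma$ with $\Lambda/2<\sigma<h$. For $\lambda\ge\lambda_*$ and $u\ge1$ with $e^{hu}\le\lambda^{3\delta}$,
\[
\frac1\lambda\int_{|\tau|\asymp\lambda}|Z_u(\sigma+i\tau)|\,d\tau\ll\lambda^{1+\epsilon}e^{-2\sigma u}\bigl(e^{hu}+\lambda^2\bigr).
\]
\end{proposition}
\begin{proof}
Apply Proposition~\ref{prop:collisions} with $\rho=1$ and with $2u$ in place of $T$, keeping only the empty words $a$ and $c$. It bounds the mean squares of $\|\nu_s\|_\lambda$ and $\|\nu_s^*\|_\lambda$ by
\[
\lambda^\epsilon e^{-2\sigma u}\bigl(e^{hu}+e^{2hu}\lambda^{-3\delta}\bigr)\ll\lambda^\epsilon e^{(h-2\sigma)u}.
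\]
Insert this in \eqref{eq:Zbound}.
\end{proof}

Fix $\chi\in C_c^\infty((-1,1))$ equal to $1$ on $[-\frac12,\frac12]$, and put
\[
E(\tau)=\sum_{w\text{ closed}}\varphi(w^\infty)\,\chi(l(w)-T)\,e^{-i\tau l(w)} .
\]

\begin{proposition}\label{prop:high}
For $N^{1/10}\le\lambda\le N$ and $1/\lambda\le\rho\le1$,
\[
\frac1\lambda\int_{\lambda\le|\tau|\le2\lambda}|E(\tau)|\,d\tau\ll N^\epsilon\Bigl(N^{1/2}\lambda\rho^{1-D}+N\lambda^{1-3\delta}\rho^{1-2\delta}+N^{2/3}\Bigr).
\]
\end{proposition}

The proof is postponed to Section~\ref{sec:high}.

\subsection{Proof of Theorems \ref{thm:explicit} and \ref{thm:main} assuming Proposition \ref{prop:high}}
We first record an inequality for $\delta\ge2/3$. Since $D\ge\delta$,
\[
\frac1{1-\theta}\ge4-2(1-\delta)\eta=\frac{2\delta(3\delta-1)}{2\delta-1}\ge\frac{6\delta}{3\delta-1},
\]
where the last step is equivalent to $(3\delta-2)^2\ge0$. Hence
\begin{equation}\label{eq:ineq}
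\theta\ge\frac12+\frac1{6\delta}\ge\max\left\{\frac1{2\delta},\frac23\right\}\qquad(\delta\ge2/3).
\end{equation}
We may assume that $T$ is large.
\medskip

\noindent\emph{Step 1: Smoothing.}
Let $\lambda_0\asymp N^{1-\theta}$. Choose $\kappa^0,\kappa\in C_c^\infty((-1,1))$ with integral $1$, where $\kappa^0\ge0$ and the moments of $\kappa$ of orders $1,\dots,J$ vanish. Here $J$ is large in terms of $\epsilon$. Write $\kappa_\lambda(t)=\lambda\kappa(\lambda t)$, and let
\[
G=\mathbf 1_{(-\infty,T]}*\kappa^0_{\lambda_0}.
\]
If $\theta\ge3/4$, put $\lambda_1=\lambda_0$ and $G_1=G$. Otherwise, put $\lambda_1=N^{\theta-1/2}$ and $G_1=G*\kappa_{\lambda_1}$. In both cases
\begin{equation}\label{eq:lambda1}
\lambda_1\le\lambda_0,\qquad\lambda_1\ll N^{1/4},\qquad N^{1/2}\lambda_1\ll N^\theta .
\end{equation}
Set $G_2=G-G_1$. We estimate $\sum_w\varphi(w^\infty)G_i(l(w))$ for $i=1,2$.
\medskip

\noindent\emph{Step 2: The frequencies up to $\lambda_1$.}
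We have $\int G_1(t)e^{st}\,dt=e^{sT}k(s)/s$, where $k$ is entire and $k(s)=1+O(1/\lambda_0)$ for bounded $s$. In vertical strips, for all $n,n'\ge0$,
\[
|\partial_\tau^nk(s)|\ll_{n,n'}(1+|\tau|)^{-n}(1+|\tau|/\lambda_1)^{-n'} .
\]
Choose $\sigma\in(\Lambda/2,\Lambda/2+\epsilon)$ with $\sigma<h$ so that $\cR_s$ has no pole with real part $\sigma$. By Propositions~\ref{prop:resolvent} and~\ref{prop:trace}, we may shift the contour from $(h+1)$ to $(\sigma)$, crossing finitely many poles. Thus
\begin{equation}\label{eq:shift}
\sum_w\varphi(w^\infty)G_1(l(w))=\mathcal M(T;\varphi)+O(N^{\theta+\epsilon})+\frac1{2\pi i}\int_{(\sigma)}Z(s)k(s)\frac{e^{sT}}s\,ds,
\end{equation}
where $\mathcal M(T;\varphi)$ is the sum of the residues of $Z(s)e^{sT}/s$ in $\Re(s)>\sigma$.

Split the integral by a smooth dyadic partition of unity in $\tau$. Bounded $\tau$ contribute $O(e^{\sigma T})$. On the piece supported in $|\tau|\asymp\lambda$, with $\lambda$ large, take
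\[
u=\min\left\{\frac{3\log\lambda}\Lambda,\ \frac T2-C_0\right\}.
\]
The constant $C_0$ is chosen so that the words omitted from $Z_u$ satisfy $l(w)\le T-1$. There are $O(e^{2hu})=O(\lambda^6)$ such words, and integration by parts in $\tau$ shows that each contributes $O(e^{\sigma T}\lambda^{-7})$. So we may replace $Z$ by $Z_u$. By Proposition~\ref{prop:low}, the piece is then
\[
\ll e^{\sigma(T-2u)}\lambda^{1+\epsilon}\bigl(e^{hu}+\lambda^2\bigr)(1+\lambda/\lambda_1)^{-5}.
\]

\emph{Case 1: $u=3\log\lambda/\Lambda$.} Here $e^{hu}=\lambda^{3\delta}\le N^{1/2}$ and $e^{-2\sigma u}\le\lambda^{-3}$. So the bound is
\[
\ll N^{1/(2\delta)+\epsilon}\bigl(\lambda^{3\delta-2}+1\bigr).
\]
For $\delta\le2/3$ this is $O(N^{\theta+\epsilon})$. For $\delta\ge2/3$ it is $O(N^{1/2+1/(6\delta)+\epsilon})$, which suffices by \eqref{eq:ineq}. This case covers $O(T)$ values of $\lambda$.

\emph{Case 2: $u=T/2-C_0$.} The bound is $\ll\lambda^{1+\epsilon}(N^{1/2}+\lambda^2)(1+\lambda/\lambda_1)^{-5}$. By \eqref{eq:lambda1}, its sum over dyadic $\lambda$ is $O(N^{\theta+\epsilon})$.

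Hence the integral in \eqref{eq:shift} is $O(N^{\theta+\epsilon})$.
\medskip

\noindent\emph{Step 3: The frequencies between $\lambda_1$ and $\lambda_0$.}
This step arises only when $\theta<3/4$, and then $\delta>2/3$. The function $G_2$ is supported in $|t-T|\le1/2$, so
\[
\sum_w\varphi(w^\infty)G_2(l(w))=\frac1{2\pi}\int\widehat G_2(\tau)E(\tau)\,d\tau,\qquad|\widehat G_2(\tau)|\ll\frac1{|\tau|}\min\left\{1,\Bigl(\frac{|\tau|}{\lambda_1}\Bigr)^J,\Bigl(\frac{\lambda_0}{|\tau|}\Bigr)^J\right\}.
\]
Since $|E(\tau)|\ll N$, only the range $N^{-\epsilon}\lambda_1\le|\tau|\le N^\epsilon\lambda_0$ matters. For $\lambda=\lambda_1^{1-v}\lambda_0^v$ with $0\le v\le1$, apply Proposition~\ref{prop:high} with
\[
\rho=\lambda_0^{-v\eta}.
\]
This choice is allowed because $0\le\eta\le1$. The logarithms of the first two terms of the bound are affine in $v$, so it is enough to check the endpoints.

At $v=0$, the two terms are $N^{1/2}\lambda_1=N^\theta$ and $N\lambda_1^{1-3\delta}$. The latter is at most $N^\theta$ by \eqref{eq:ineq}. At $v=1$, they are
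\[
N^{1/2}\lambda_0^{1-(1-D)\eta}\qquad\text{and}\qquad N\lambda_0^{1-3\delta+(2\delta-1)\eta}=N/\lambda_0 .
\]
Both are $\asymp N^\theta$ by \eqref{eq:theta}. The third term satisfies $N^{2/3}\le N^\theta$. For $\lambda$ within a factor $N^\epsilon$ of an endpoint, we use the value of $\rho$ at that endpoint. Altogether,
\begin{equation}\label{eq:smoothed}
\sum_w\varphi(w^\infty)G(l(w))=\mathcal M(T;\varphi)+O(N^{\theta+\epsilon}).
\end{equation}

\noindent\emph{Step 4: Removing the smoothing.}
The constant weight $\varphi=1$ satisfies \eqref{eq:Holder}. Apply \eqref{eq:smoothed} to it at $T\pm2/\lambda_0$ and subtract. Since $\kappa^0\ge0$ and $\partial_T\mathcal M(T;1)\ll N^{1+\epsilon}$, there are $O(N^{\theta+\epsilon})$ closed words with $|l(w)-T|\le1/\lambda_0$. So $G$ may be replaced by $\mathbf 1_{(-\infty,T]}$ in \eqref{eq:smoothed}. By \eqref{eq:coding},
\[
\Psi(T;f)=\mathcal M(T;\varphi)+O(N^{\theta+\epsilon}).
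\]
The main term is a finite sum of terms $\Pi_j(T;f)e^{s_jT}$, where the $s_j$ are poles of $\cR_s$ with $\Re(s_j)\le h$. By Proposition~\ref{prop:trace}, the degrees are bounded and the coefficients are $O(\|f\|_{C^2})$. Comparing with \eqref{eq:Margulis}, we see that the terms with $\Re(s_j)=h$ add up to $h^{-1}e^{hT}\int f\,d\mu$. This proves the expansion in Theorem~\ref{thm:explicit}.
\medskip

\noindent\emph{Step 5: Pinching.}
Suppose that the curvature takes values in $[-b^2,-1]$. We may take for $\psi^u$ the unstable solution of the Riccati equation, which takes values in $[1,b]$. Thus $\Lambda\le b$. Moreover, $h$ is at least the Liouville average of $\psi^u$, which exceeds $1$ unless the curvature is identically $-1$. So $\delta>1/b$ in non-constant curvature, while $\delta=1$ in constant curvature. Taking $b=2$ completes the proof of Theorem~\ref{thm:explicit}.

Under the hypothesis of Theorem~\ref{thm:main}, we get $\delta>2/3$, so $\eta>0$. Lemma~\ref{lem:D} gives $D<1$. Hence $\theta<3/4$, which proves part (1). For part (2), subtract the expansions at $T+\Delta$ and $T$. Each secondary term changes by $O(\Delta e^{(\Re(s_j)+\epsilon)T})$, and $e^{\theta_0hT}\le\Delta e^{hT}e^{-(3/4-\theta_0)hT}$. \qed

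\subsection{Estimate of the highest frequencies}\label{sec:high}

\begin{proof}[Proof of Proposition \ref{prop:high}]
We use the notation of Section~\ref{sec:collisions}, with $C$ large.
\medskip

\noindent\emph{Step 1: Cutting a closed word.}
Given an infinite path, let $a$ be its prefix in $\cS(\rho)$. For $k\ge0$, let $P_k$ consist of the next $k$ edges, and let $c_k\in\cS(\rho)$ be the block which follows $P_k$. By \eqref{eq:rho}, the word $aP_kc_k$ is a prefix of $aP_{k+1}c_{k+1}$, and the two differ by $O(1)$ edges. So
\[
g(k)=\ell_a+2\ell_{P_k}+\ell_{c_k}
\]
has bounded increments and tends to infinity. Stop at the first $k$ with $g(k)\ge T$. Then either $k=0$ or $g(k)=T+O(1)$. The decision to stop involves only the edges of $aP_kc_k$. We obtain a family $\cT$ of words, each with a distinguished factorization $aPc$, such that every infinite path has exactly one prefix in $\cT$.

Let $\cV$ be the set of closed words
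\[
w=aPcQ\qquad\text{with}\qquad aPc\in\cT,\quad P\in\cP(a,c),\quad Q\in\cP(c,a).
\]
The factorization is unique. For fixed $a$ and $c$, the conditions on $P$ and on $Q$ are independent of each other. All $w\in\cV$ satisfy $l(w)=T+O(1)$.

Let $w$ be closed with $|l(w)-T|\le1$. If $w$ has a prefix in $\cT$, then $g(k)=T+O(1)$ even when $k=0$, and hence $w\in\cV$. Otherwise, $w$ is a prefix of some $aPc\in\cT$. Then $\ell_a+\ell_P+\ell_c\ge T-O(1)$, which forces $\ell_P=O(1)$, and so $\rho_w\gg\rho^2$. Such a word can be written as $a'c'$ with $\rho_{a'},\rho_{c'}\gg\rho$, and then $N^{1/2}e^{-h(\ell_{a'}+\ell_{c'})/2}\asymp1$. By \eqref{eq:Renyi}, there are $O(N^{1/2}\rho^{-D-\epsilon})$ words of this kind. Their contribution is acceptable, because $\rho\lambda\ge1$.

For $w\in\cV$, we replace $\varphi(w^\infty)$ by $\varphi(aPc)$. Since $\ell_{aPc}\ge T/2-O(1)$, it follows from \eqref{eq:Holder} and \eqref{eq:sums} that the total error is
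\[
\ll\sum_{n\ge T/2-O(1)}e^{hn/3}e^{h(T-n)}\ll N^{2/3}.
\]
Finally, we remove $\chi$ by Fourier inversion. Shifts of $\tau$ by more than $\lambda/2$ contribute $O(1)$. It therefore suffices to bound the average over $|\tau|\asymp\lambda$ of the absolute value of
\[
E_1(\tau)=\sum_{w=aPcQ\in\cV}\varphi(aPc)\,e^{-i\tau l(w)} .
\]

\noindent\emph{Step 2: Separating the two segments.}
For $c\in\cC$, put $\Phi_c(x,z)=\Phi(x,\check v_cz)-\Phi(x,z_c)$. This function has the form \eqref{eq:Phi}, with density $L(x,\check v_cz)\,\check v_c'(z)$. By \eqref{eq:rho}, the phases $\Phi_c/\rho$ are admissible, uniformly in $c$.

For $w=aPcQ$, we have $l(w)=r_{Pc}(y)+r_{Qa}(y')$ for some $y\in U_{Qa}$ and $y'\in U_{Pc}$. By \eqref{eq:length},
\[
r_{Pc}(y)=\ell_{Pc}+\Phi(y,z_c)+\Phi_c(y,z_P).
\]
Replace $y$ by $x_{Qa}$ in the second term, and by $x_Q$ in the third. Each replacement costs $O(\rho\rho_Q)$. Treat $r_{Qa}(y')$ in the same way. Using \eqref{eq:length} once more, we obtain
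\begin{equation}\label{eq:separate}
l(w)=\ell_{aPc}+\ell_{cQa}-\ell_a-\ell_c+\Phi_c(x_Q,z_P)+\Phi_a(x_P,z_Q)+O\bigl(\rho(\rho_P+\rho_Q)\bigr).
\end{equation}
For fixed $a$ and $c$, we have $\sum_P\rho_P\ll1$ and $\sum_Q\rho_Q\ll1$ by \eqref{eq:sums}. So, by \eqref{eq:diag}, dropping the error term in \eqref{eq:separate} changes $E_1(\tau)$ by
\[
\ll\lambda\rho\sum_{a,c}\#\cP(a,c)\ll N^{1/2}\lambda\rho^{1-D-\epsilon}.
\]

\noindent\emph{Step 3: The trace.}
Let $\cB^{(a)}$ and $\cB^{(c)}$ be the operators with kernels $e^{-i\tau\Phi_a}$ and $e^{-i\tau\Phi_c}$. Put
\[
\nu_{a,c}=\sum_{P\in\cP(a,c):\ aPc\in\cT}\varphi(aPc)\,e^{-i\tau\ell_{aPc}}\delta_{(x_P,z_P)},\qquad\nu'_{c,a}=\sum_{Q\in\cP(c,a)}e^{-i\tau\ell_{cQa}}\delta_{(x_Q,z_Q)},
\]
where the first sum runs over the words of $\cT$ whose distinguished factorization is $aPc$. After Step 2, the part of $E_1(\tau)$ with given $a$ and $c$ equals
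\[
e^{i\tau(\ell_a+\ell_c)}\operatorname{Tr}\bigl(\cB^{(c)}\,\nu_{a,c}\,\cB^{(a)}\,\nu'_{c,a}\bigr).
\]
Apply Lemma~\ref{lem:B} to the phases $\Phi_a/\rho$ and $\Phi_c/\rho$, at the frequency $\rho\tau$. Both operators map $H^*_{\rho\lambda}$ to $H_{\rho\lambda}$ with norm $O((\rho\lambda)^{1/2+\epsilon})$. Hence the trace is
\[
\ll(\rho\lambda)^{1+\epsilon}\bigl(\|\nu_{a,c}\|_{\rho\lambda}^2+\|\nu'_{c,a}\|_{\rho\lambda}^2\bigr).
\]
We average over $\tau$, sum over $a$ and $c$, and apply Proposition~\ref{prop:collisions}. The result is
\[
\ll N^\epsilon\rho\lambda\Bigl(N^{1/2}\rho^{-D}+N\lambda^{-3\delta}\rho^{-2\delta}\Bigr),
\]
which is the required bound.
\end{proof}

\end{document}
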